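\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{q}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\Hy}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ts}{\widetilde S}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}

\title{Asymptotically geodesic hypersurfaces with no hyperbolic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed arithmetic hyperbolic $(n+1)$-manifold of type I, $n\ge4$, contains a sequence of stable minimal hypersurfaces that are asymptotically geodesic, strongly filling and equidistributing, and whose fundamental groups are not quasi-isometric to any symmetric space. These hypersurfaces are manifolds of Gromov--Thurston type, which answers a question of Han--Jiang. As a corollary, the ambient lattice virtually splits over convex cocompact subgroups that have critical exponent arbitrarily close to $n-1$ and an $(n-1)$-sphere as limit set, but are not isomorphic to lattices of $\SO(n,1)$.
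\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic $(n+1)$-manifold. Hypersurfaces of $M$ are closed, connected and smoothly immersed. A sequence $S_i$ of them is \emph{asymptotically geodesic} if $\|\sff_{S_i}\|_{L^\infty}\to0$. It is \emph{equidistributing} if the probability measures it induces on the Grassmann bundle $\mathcal G_nM$ converge to the Liouville measure. A hypersurface is \emph{strongly filling} if any two points of $\partial\Hy^{n+1}$ are separated by the limit set of one of its lifts.

Han and Jiang \cite{HJ} constructed sequences of non-totally geodesic hypersurfaces with these three properties in arithmetic manifolds of type I. Each of their hypersurfaces is itself a hyperbolic manifold. For $n\le3$ this is unavoidable, because a hypersurface with small principal curvatures is negatively curved. For $n\geq 4$ they ask whether negatively curved manifolds of Gromov--Thurston type, which have no hyperbolic structure, can be immersed $\pi_1$-injectively in hyperbolic manifolds at all. We show that they can, in every manifold of type I, and with all three properties.

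\begin{theorem}\label{main}
Let $M$ be a closed arithmetic hyperbolic $(n+1)$-manifold of type I, with $n\ge4$. Then $M$ contains a sequence of $\pi_1$-injective stable minimal hypersurfaces $S_i$ such that
\begin{enumerate}
\item the $S_i$ are asymptotically geodesic, strongly filling and equidistributing;
\item $S_i$ is homeomorphic to a hyperbolic cone manifold, singular along a closed totally geodesic submanifold of codimension $2$, with cone angles tending to $2\pi$;
\item $\pi_1(S_i)$ is not quasi-isometric to any symmetric space. In particular, no finite cover of $S_i$ is homotopy equivalent to a closed locally symmetric manifold.
\end{enumerate}
\end{theorem}

Properties (2) and (3), together with negative curvature, are what we mean by \emph{Gromov--Thurston type}. We do not claim that the $S_i$ are the cyclic branched covers of \cite{GT}.

If the limit set of a convex cocompact group is a topological $(n-1)$-sphere, then its critical exponent $\delta$ is at least $n-1$. Equality forces the group to act cocompactly on a copy of $\Hy^n$ \cite{BK,Ka2}. The next corollary shows that near-equality does not determine even the quasi-isometry type, and that this happens among the subgroups of one fixed lattice.

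\begin{cor}\label{groups}
Let $\Gamma$ be a cocompact arithmetic lattice of type I in $\SO(n+1,1)^\circ$, with $n\ge4$. For every $\epsilon>0$ there is a Zariski dense convex cocompact subgroup $H<\Gamma$ such that
\begin{enumerate}
\item the limit set of $H$ is a topological $(n-1)$-sphere, and $n-1<\delta(H)<n-1+\epsilon$;
\item $H$ is not quasi-isometric to any symmetric space;
\item a finite-index subgroup of $\Gamma$ splits over $H$.
\end{enumerate}
\end{cor}

Our second theorem is the obstruction behind Theorem \ref{main}(3). It uses no arithmetic.

\begin{defi}[Right-angled doubles]\label{double}
Let $\Lambda\backslash\Hy^n$ be a closed hyperbolic manifold with two embedded, two-sided, totally geodesic hypersurfaces that are transverse to each other. Let $\A_1,\A_2$ be the two families of lifts. A \emph{chamber} $C$ is the closure of a component of the complement of these hyperplanes. Let $\Lambda_C$ be its stabilizer. Let $W_C$ be the right-angled Coxeter group with a generator $s_f$ for each facet $f$ of $C$, where $s_f$ and $s_g$ commute when $f\cap g\ne\emptyset$. The \emph{right-angled double} of $C$ is
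\[
\Delta_C=W_C\rtimes\Lambda_C .
\]
\end{defi}

Thus $\Delta_C$ is the fundamental group of the orbifold obtained by declaring the faces of $\Lambda_C\backslash C$ to be mirrors that meet at right angles, whatever their actual angles are. We call an action \emph{geometric} if it is isometric, proper and cocompact.

\begin{theorem}\label{obstruction}
Let $n\ge4$. Suppose that for every chamber $C$ the group $\Delta_C$ acts geometrically on a negatively curved symmetric space of dimension $n$. Then the hyperplanes of $\A_1$ and $\A_2$ are orthogonal wherever they meet.
\end{theorem}

\subsection{Outlines of proofs}
For Theorem \ref{main}, we take a closed totally geodesic hypersurface and two orthogonal families of mirrors in an arithmetic orbifold commensurable with $M$. The mirrors are almost, but not exactly, orthogonal to the hypersurface. We cut the hypersurface along the mirrors, keep one piece, and unfold it by the reflections. The result is a pleated hypersurface with small bending angles, invariant under a copy of $\Delta_C$. This group lies in the ambient lattice because the reflections do.

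The traces of the two families on the hypersurface are not orthogonal, so the unfolded hypersurface has cone singularities. We write it as the zero set of an invariant piecewise linear function, mollify that function, and perturb the new zero set to a minimal hypersurface. Equidistribution is inherited from that of totally geodesic hypersurfaces.

For Theorem \ref{obstruction}, we apply Mostow rigidity twice. In dimension $n-1$, it shows that a hyperbolic structure on the double contains a right-angled chamber whose facets are isometric to those of $C$. These new chambers can be glued in the original pattern. This gives a hyperbolic structure on $\Lambda\backslash\Hy^n$ in which the two hypersurfaces are orthogonal. Mostow rigidity in dimension $n$ identifies it with the original structure.

\subsection{Some histories and motivations}
Kahn--Markovi\'c \cite{KM} found nearly geodesic surfaces in all closed hyperbolic $3$-manifolds, and Al Assal--Lowe \cite[Question 2]{AL} asked for the analogue in higher dimensions. Han--Jiang \cite{HJ} treated manifolds of type I by bending along disjoint loci, which does not change the intrinsic geometry. They also showed that asymptotically geodesic hypersurfaces make $\pi_1(M)$ virtually special. Whether \emph{every} closed hyperbolic manifold contains such hypersurfaces is not settled here. Our subject is the topology of those that exist.

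Johnson--Millson \cite{JM} showed that bending a fixed manifold along crossing loci can be obstructed. We avoid this difficulty by allowing the manifold to change.

Gromov--Thurston \cite{GT} constructed closed manifolds with curvature arbitrarily close to $-1$ and no hyperbolic metric. The idea of applying Mostow rigidity to the fixed hypersurface of a reflection is theirs. They also suggested bending their manifolds in $\Hy^{n+1}$. Monclair--Schlenker--Tholozan \cite{MST} carried this out to obtain hyperbolic ends and anti-de Sitter manifolds, and Kapovich \cite{Ka1} obtained convex projective structures. In low dimensions, Lee--Marquis \cite{LM} found quasi-Fuchsian reflection groups that are not lattices. These works do not place the groups in a prescribed lattice.

The unfolding in Definition \ref{double} is the standard reflection construction \cite{Da}. The congruence argument in Lemma \ref{separation} goes back to Millson \cite{Mi} and Millson--Raghunathan \cite{MR}.

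\smallskip
\textbf{Outline.} Section \ref{prelim} collects the results we quote. Section \ref{doubles} proves Theorem \ref{obstruction}. Section \ref{constructions} constructs the hypersurfaces and proves Theorem \ref{main} and Corollary \ref{groups}.

\section{Preliminaries}\label{prelim}

\subsection{Arithmetic manifolds}
Let $k\subset\mathbb R$ be a totally real number field with ring of integers $\mathcal O$. Let $q$ be a quadratic form over $k$ of signature $(n+1,1)$ whose nontrivial Galois conjugates are positive definite. Write $\langle\cdot,\cdot\rangle$ for its bilinear form, and take one sheet of $\{q=-1\}$ as $\Hy^{n+1}$.

We may assume that $q$ is diagonal with integral coefficients in the basis $e_0,\dots,e_{n+1}$ of $\mathcal O^{n+2}$, and that $q(e_j)>0$ for $j\le n$. Let $\Gamma_0$ be the group of isometries of $(\mathcal O^{n+2},q)$ that preserve $\Hy^{n+1}$. A lattice is \emph{of type I} if it is commensurable with such a group.

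We use the following standard facts \cite{VS}. The group $\Gamma_0$ is cocompact if and only if $q$ is anisotropic over $k$. In that case, let $v\in\mathcal O^{n+2}$ satisfy $q(v)>0$. Then the $\Gamma_0$-orbit of the hyperplane $v^\perp$ is locally finite, and the stabilizer of $v$ acts cocompactly on $v^\perp$.

\subsection{Nearly geodesic hypersurfaces}
\begin{lem}[\cite{Ep}; {\cite[Section 4]{ES}}]\label{nearly}
Let $\ts\to\Hy^{n+1}$ be a complete connected immersed hypersurface with principal curvatures in $[-\epsilon,\epsilon]$, where $\epsilon<1$. Then $\ts$ is a properly embedded copy of $\mathbb R^n$ with sectional curvature in $[-1-\epsilon^2,-1+\epsilon^2]$. The inclusion extends continuously to an embedding of the visual sphere of $\ts$.
\end{lem}

The geodesics of $\ts$ have curvature at most $\epsilon$ in $\Hy^{n+1}$. Comparison with curves of constant curvature gives
\begin{equation}\label{bilip}
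d_{\Hy^{n+1}}\ge\sqrt{1-\epsilon^2}\;d_{\ts}.
\end{equation}
It also shows that a ray of $\ts$ and the hyperbolic ray tangent to it have endpoints at visual distance $O(\epsilon)$, as seen from their common origin.

\subsection{Rigidity and equidistribution}
\begin{theorem}[Mostow \cite{Mo}]\label{mostow}
Two geometric actions of a group on $\Hy^m$, $m\ge3$, are conjugate by a unique isometry.
\end{theorem}

\begin{theorem}[Sullivan, Tukia \cite{Tu}, Pansu \cite{Pa}, Chow \cite{Ch}]\label{qi}
A finitely generated group that is quasi-isometric to a negatively curved symmetric space of dimension at least $3$ acts geometrically on that space.
\end{theorem}

\begin{theorem}[Mozes--Shah \cite{MS}]\label{ms}
In a closed hyperbolic $(n+1)$-manifold $M$, $n\ge2$, every sequence of distinct closed totally geodesic hypersurfaces is equidistributing. Here hypersurfaces are distinct if their images are.
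\end{theorem}

We also use Poincar\'e's theorem \cite{VS}. Suppose a convex polyhedron has a locally finite family of facets and only right dihedral angles. Then the reflections in its facets generate the corresponding right-angled Coxeter group, and the polyhedron is a strict fundamental domain.

\section{Right-angled doubles and Mostow rigidity}\label{doubles}

\subsection{Basics}
We keep the notation of Definition \ref{double}. For a facet $f$ of $C$, let $H_f$ be its hyperplane and $\Lambda_f$ its stabilizer in $\Lambda$. Two-sidedness gives $\Lambda_f<\Lambda_C$. Faces of codimension $2$ are called \emph{ridges}, and there are no faces of higher codimension. Since the arrangement is locally finite and $\Lambda$ is cocompact, every chamber, facet and ridge is cocompact under its stabilizer.

\begin{lem}\label{faces}
Let $f,g$ be distinct facets of $C$.
\begin{enumerate}
\item If $H_f$ meets $H_g$, then $f\cap g=H_f\cap H_g$.
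\item The facet $f$ has either no ridges or at least two.
\item Some facet of $C$ is disjoint from $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The hyperplanes $H_f,H_g$ belong to different families. So the hyperplane of any third facet $h$ is disjoint from one of them, say $H_f$. As $H_f$ contains $f$, it lies on the same side of $H_h$ as $C$. Hence $H_f\cap H_g\subset C$.

(2) A facet with exactly one ridge is a half-space of $H_f$, and a half-space has no cocompact group of isometries.

(3) For the same reason, $C$ has at least two facets. This settles the case where $f$ has no ridge. Otherwise let $g$ be adjacent to $f$. By (2), $g$ is adjacent to a second facet $f'$. The hyperplanes $H_f$ and $H_{f'}$ belong to the same family, so they are disjoint.
\end{proof}

Let $U_C=(W_C\times C)/\!\sim$, where $(w,x)\sim(ws_f,x)$ for $x\in f$. This is a hyperbolic cone manifold on which $\Delta_C$ acts geometrically. A ridge of $C$ with dihedral angle $\theta$ gives cone angle $4\theta$.

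Let $W_f<W_C$ be generated by the $s_g$ with $g$ adjacent to $f$, and put $Z_f=W_f\rtimes\Lambda_f$. This group centralizes $s_f$. The fixed set of $s_f$ in $U_C$ is $U_f=W_f\cdot f$. It separates $U_C$ into two sides that are exchanged by $s_f$ \cite[Chapter 5]{Da}.

The facet $f$ is bounded in $H_f$ by pairwise disjoint ridges. If $s_g$ acts on $H_f$ as the reflection in $f\cap g$, then Poincar\'e's theorem gives a geometric action
\begin{equation}\label{wall}
Z_f\curvearrowright H_f\cong\Hy^{n-1}.
\end{equation}

\subsection{The chamber of a hyperbolic double}
\begin{prop}\label{chamber}
Let $n\ge4$, and let $\Delta_C$ act geometrically on a negatively curved symmetric space $Y$ of dimension $n$. Then $Y=\Hy^n$ after rescaling. Moreover, there are a $\Lambda_C$-invariant and $\Lambda_C$-cocompact right-angled convex polyhedron $C'\subset Y$ and a $\Lambda_C$-equivariant homeomorphism $\phi\colon\partial C\to\partial C'$ that maps each facet isometrically onto a facet.
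\end{prop}

\begin{proof}
\emph{Step 1: the generators act as reflections.} By Lemma \ref{faces}(3), $s_f$ lies in an infinite dihedral subgroup and so has infinitely many conjugates. The kernel of the action is finite, so $s_f$ acts nontrivially. Its fixed set $H_f'$ is a nonempty proper totally geodesic subspace on which $Z_f$ acts properly.

By \eqref{wall}, $Z_f$ has virtual cohomological dimension $n-1$. Hence $H'_f$ has dimension $n-1$, and $Z_f$ acts cocompactly on it. A negatively curved symmetric space with a totally geodesic hypersurface is real hyperbolic. We rescale so that $Y=\Hy^n$.

\emph{Step 2: the facets.} Since $n-1\ge3$, Theorem \ref{mostow} gives a unique $Z_f$-equivariant isometry $\phi_f\colon H_f\to H'_f$. By uniqueness, the family $(\phi_f)$ is $\Lambda_C$-equivariant.

Let $g$ be adjacent to $f$. Then $s_g$ commutes with $s_f$ and acts nontrivially on $H_f'$. Therefore $H'_f\perp H'_g$ and
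\[
\phi_f(f\cap g)=H'_f\cap H'_g=\phi_g(f\cap g).
\]
Both $\phi_f$ and $\phi_g$ are equivariant under the stabilizer of $f\cap g\cong\Hy^{n-2}$. This stabilizer is a lattice, so its centralizer in the isometry group of the ridge is trivial. Hence $\phi_f=\phi_g$ on $f\cap g$.

If instead $g$ is disjoint from $f$, then $s_fs_g$ has infinite order. It fixes no point of $Y$, so $H_f'\cap H_g'=\emptyset$.

\emph{Step 3: the polyhedron.} Let $\psi\colon U_C\to Y$ be a coarsely equivariant quasi-isometry. The group $Z_f$ is cocompact on both $U_f$ and $H_f'$, so $\psi(U_f)$ is at finite Hausdorff distance from $H'_f$.

The complement of a large neighborhood of $H'_f$ has two components. A quasi-inverse of $\psi$ sends each of them into a single side of $U_f$. These sides are different, because $s_f$ exchanges the components. Let $Y_f$ be the closed half-space bounded by $H'_f$ that corresponds to the side containing $C$. The family $(Y_f)$ is $\Lambda_C$-equivariant.

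Suppose $g$ is disjoint from $f$. Then $U_g$ lies on the same side of $U_f$ as $C$. The hyperplane $H_g'$ is disjoint from $H'_f$ and lies in no bounded neighborhood of it. It follows that $H_g'\subset Y_f$.

Put $C'=\bigcap_fY_f$. The family $(H_f')$ is locally finite because the action is proper. By the last paragraph, $C'\cap H'_f$ is cut out of $H_f'$ by the half-spaces $Y_g$ with $g$ adjacent to $f$. Each of these half-spaces contains the boundaries of all the others. The set $\phi_f(f)$ has the same description, and by Lemma \ref{faces}(2) this description determines it. So $C'\cap H'_f=\phi_f(f)$.

Thus $C'$ is a right-angled polyhedron, and the maps $\phi_f|_f$ assemble to $\phi$. By Poincar\'e's theorem $C'$ is a strict fundamental domain for $W_C$. Hence $\Lambda_C\backslash C'=\Delta_C\backslash Y$ is compact.
\end{proof}

\subsection{Proof of Theorem \ref{obstruction}}
Apply Proposition \ref{chamber} to one chamber in each $\Lambda$-orbit, and transport the result by $\Lambda$ to the other chambers. Each facet of the arrangement belongs to exactly two chambers $C_1,C_2$. Glue $C_1'$ to $C_2'$ along the corresponding facets by means of the two maps $\phi$. Call the resulting space $Y'$.

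The gluing maps are compatible along ridges, and exactly four right angles meet at each ridge. So $Y'$ is a hyperbolic manifold without singularities. The group $\Lambda$ acts geometrically on $Y'$, so $Y'$ is complete.

The cover of $Y'$ by the polyhedra $C'$ and the cover of $\Hy^n$ by the chambers have the same nerve. In both covers all nonempty intersections are convex. By the nerve theorem $Y'$ is contractible, and hence isometric to $\Hy^n$.

Let $H\in\A_1\cup\A_2$. Since all dihedral angles in $Y'$ are right, the facets contained in $H$ assemble to a hyperplane $H'\subset Y'$. It is invariant under the stabilizer of $H$ in $\Lambda$. If $H_1\in\A_1$ meets $H_2\in\A_2$, then $H_1'\perp H_2'$.

Theorem \ref{mostow} gives a $\Lambda$-equivariant isometry $\Hy^n\to Y'$. It takes $H$ to $H'$, since each is the convex hull of the limit set of the same subgroup. Therefore $H_1\perp H_2$. \qed

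\section{Constructions}\label{constructions}

Let $M=\Gamma\backslash\Hy^{n+1}$ be as in Theorem \ref{main}, with $\Gamma$ commensurable with $\Gamma_0$. The construction depends on a large integer $T$ and a number $R>10$. Implied constants are independent of both unless we indicate otherwise. Put
\[
v=Te_0+e_1+e_2,\qquad P=v^\perp,\qquad \Pi_1=e_1^\perp,\qquad \Pi_2=e_2^\perp .
\]
The reflections in $\Pi_1$ and $\Pi_2$ belong to $\Gamma_0$. We write $\hat w=w/\sqrt{q(w)}$. Then
\begin{equation}\label{tilt}
\langle\hat v,\hat e_i\rangle=O(1/T)\qquad(i=1,2).
\end{equation}
The hyperplane $P\cap\Pi_i$ of $P$ has normal $u_i=e_i-\frac{q(e_i)}{q(v)}v$, and
\begin{equation}\label{angle}
\langle u_1,u_2\rangle=-\frac{q(e_1)q(e_2)}{q(v)}\ne0 .
\end{equation}
So the two traces meet at an angle $\theta_T\neq\pi/2$, and $\theta_T\to\pi/2$ as $T\to\infty$.

\subsection{Unfolding a chamber}
\begin{lem}\label{separation}
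The stabilizer of $v$ in $\Gamma_0$ has a torsion-free subgroup $\Lambda$ of finite index with the following properties.
\begin{enumerate}
\item Distinct members of $\Lambda\Pi_i$ are at distance greater than $R$.
\item A member of $\Lambda\Pi_1$ and a member of $\Lambda\Pi_2$ are either at distance greater than $R$ or orthogonal. In the second case their traces on $P$ meet at the angle $\theta_T$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda$ consist of the elements of the stabilizer that are congruent to the identity modulo a large integer $N$. For $\lambda\in\Lambda$ and $i,j\in\{1,2\}$, the number
\[
x=\langle\lambda e_i,e_j\rangle-\langle e_i,e_j\rangle
\]
lies in $N\mathcal O$. By the Cauchy--Schwarz inequality for the conjugate forms, its nontrivial Galois conjugates are bounded by a constant $c$ depending only on $q$. If $x\ne0$, taking the norm gives $|x|\ge N^{d}/c^{\,d-1}$, where $d=[k:\mathbb Q]$. For large $N$ this forces $d(\lambda\Pi_i,\Pi_j)>R$.

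If $x=0$ and $i=j$, then $q(\lambda e_i-e_i)=0$. Since $q$ is anisotropic, $\lambda e_i=e_i$. If $x=0$ and $i\ne j$, then $(v,\lambda e_i,e_j)$ has the same Gram matrix as $(v,e_i,e_j)$, which gives (2).
\end{proof}

Let $\A_i=\Lambda\cdot(P\cap\Pi_i)$. These families descend to transverse embedded hypersurfaces of the closed manifold $\Lambda\backslash P$. They are two-sided, because $\langle\lambda e_i,v\rangle=\langle e_i,v\rangle\neq0$ excludes $\lambda e_i=-e_i$. By \eqref{angle} and Theorem \ref{obstruction}, we can fix a chamber $C\subset P$ such that
\begin{equation}\label{choice}
\begin{gathered}
\Delta_C\text{ has no geometric action on a negatively curved}\\
\text{symmetric space of dimension }n.
\end{gathered}
\end{equation}

Each facet $f$ of $C$ lies in a unique member $\Pi_f$ of $\Lambda\Pi_1\cup\Lambda\Pi_2$. We call it the \emph{mirror} of $f$, and denote its normal by $e_f\in\Lambda e_1\cup\Lambda e_2$. Let $\widehat C\subset\Hy^{n+1}$ be the intersection of the half-spaces that are bounded by the mirrors and contain $C$. Then $\widehat C\cap P=C$.

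\begin{prop}\label{unfold}
Sending $s_f$ to the reflection in $\Pi_f$ embeds $\Delta_C$ in $\Gamma_0$. The polyhedron $\widehat C$ is a strict fundamental domain for $W_C$, and $U_C$ is equivariantly homeomorphic to $U=W_C\cdot C\subset\Hy^{n+1}$.
\end{prop}

\begin{proof}
By Lemmas \ref{faces}(1) and \ref{separation}, two mirrors are orthogonal if their facets meet. Otherwise they are disjoint, and each lies on the same side of the other as $C$. So $\widehat C$ is a right-angled polyhedron with the same pattern of facets as $C$. Poincar\'e's theorem shows that $W_C$ acts faithfully, with strict fundamental domain $\widehat C$. This identifies $U_C$ with $U$.

The group $\Lambda_C$ preserves $\widehat C$. It therefore normalizes $W_C$ and meets it trivially. Finally, the reflection in $\Pi_f$ is $\Lambda$-conjugate to the reflection in $\Pi_1$ or $\Pi_2$, so it lies in $\Gamma_0$.
\end{proof}

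\subsection{The asymptotically geodesic property and $\pi_1$-injectivity}
\begin{prop}\label{smooth}
For large $T$ there is a $\Delta_C$-invariant smooth minimal hypersurface $\ts\subset\Hy^{n+1}$ with $\|\sff_{\ts}\|_{L^\infty}=O(1/T)$. There is an equivariant homeomorphism $U\to\ts$ whose restriction to each translate of $C$ is $O(1/T)$-close to the inclusion in the $C^1$ topology.
\end{prop}

\begin{proof}
\emph{Step 1: a defining function.} Put $\ell(y)=\langle\hat v,y\rangle$. Define $u\colon\Hy^{n+1}\to\mathbb R$ by
\[
u(wy)=\ell(y)\qquad(w\in W_C,\ y\in\widehat C).
\]
This function is continuous and $\Delta_C$-invariant, and its zero set is $U$.

Let $x\in C$ and $B=B(x,4)$. By Lemma \ref{separation}, $B$ meets at most two mirrors, and if it meets two they are orthogonal. Let $\Phi$ be the group generated by their reflections. The folding map $\Hy^{n+1}\to\widehat C$ is $1$-Lipschitz and fixes $x$, so $B$ meets no translate of any other facet of $\widehat C$. Hence $B\subset\Phi\widehat C$.

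On $B\cap w\widehat C$, with $w\in\Phi$, we have $u(y)=\langle w\hat v,y\rangle$. This differs from $\ell(y)$ by at most two terms of the form $-2\langle\hat v,\hat e_f\rangle\langle\hat e_f,y\rangle$, where $\Pi_f$ meets $B$. Since $|\langle\hat e_f,y\rangle|=\sinh d(y,\Pi_f)\le\sinh8$, it follows from \eqref{tilt} that
\begin{equation}\label{close}
\|u-\ell\|_{C^{0,1}(B)}=O(1/T).
\end{equation}

\emph{Step 2: smoothing.} Let $\bar u$ be the convolution of $u$ with a fixed smooth radial kernel supported in radius $1$. The average of the position vector over a sphere is a positive multiple of its center. So we can normalize the kernel to fix all linear functions. Then $\bar u$ is smooth and $\Delta_C$-invariant, and \eqref{close} gives
\[
\|\bar u-\ell\|_{C^j(B(x,3))}=O_j(1/T)\qquad(j\ge0).
\]

Let $\ts_0$ be the set of zeros of $\bar u$ within distance $1$ of $U$. Near each $x\in C$ it is a graph over $P$ with $C^j$ norm $O_j(1/T)$. By invariance, the second fundamental form of $\ts_0$ and each of its derivatives are $O(1/T)$ everywhere.

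Near $U$, both $u$ and $\bar u$ increase at a definite rate along the gradient lines of $\bar u$. Following these lines for a distance $O(1/T)$ gives an equivariant homeomorphism $U\to\ts_0$. By the two estimates above, it is $O(1/T)$-close in $C^1$ to the inclusion on each translate of $C$. In particular $\ts_0$ is connected and $\Delta_C$-cocompact.

\emph{Step 3: the minimal perturbation.} The group $\Delta_C$ preserves the coorientation of $\ts_0$ given by $\bar u$. The normal graph of an invariant function $\varphi$ has mean curvature
\[
h_0+J\varphi+Q(\varphi),\qquad J=\nabla^*\nabla+n-|\sff_{\ts_0}|^2 .
\]
Here $\|h_0\|_{C^{0,1/2}}=O(1/T)$ and $Q(0)=0$. On the ball of small radius $r$, the map $Q\colon C^{2,1/2}\to C^{0,1/2}$ has Lipschitz constant $O(r)$.

For large $T$ we have $n-|\sff_{\ts_0}|^2\ge1$. By the maximum principle and the Schauder estimates, $J$ has a bounded inverse on invariant functions. The bounds are uniform in $T$ and $R$, because $\ts_0$ is uniformly locally close to a hyperplane. The contraction principle gives an invariant solution of $h_0+J\varphi+Q(\varphi)=0$ with $\|\varphi\|_{C^{2,1/2}}=O(1/T)$. It is smooth by elliptic regularity. Its graph is $\ts$.
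\end{proof}

The group $H=\Delta_C\cap\Gamma$ is torsion-free and has finite index in $\Delta_C$. Put
\[
S_{T,R}=H\backslash\ts\longrightarrow M .
\]
This is a closed minimal hypersurface. It is stable because $|\sff|^2<n$. By Lemma \ref{nearly}, $\ts$ is simply connected. So $\pi_1(S_{T,R})=H$ injects in $\Gamma$.

\subsection{The equidistribution}
\begin{lem}\label{folner}
For large $T$,
\[
\area(\Lambda_C\backslash\partial C)=O(e^{-R/2})\,\vol(\Lambda_C\backslash C).
\]
\end{lem}

\begin{proof}
Let $V_m$ be the volume of a ball of radius $R/2$ in $\Hy^m$. A ball of this radius in $P$ meets at most two of the hyperplanes $H_f$. So it meets $\partial C$ in a set of area at most $2V_{n-1}$.

Now let $x\in\partial C$. Consider the inward unit normals $\nu$ of the hyperplanes $H_f$ that meet $B(x,R/2)$. A ray from $x$ whose direction pairs nonnegatively with each $\nu$ stays in $C$ up to time $R/2$. If there are two such normals, their inner product is at least $-1/2$ for large $T$, and one of them is tangent to $P$ at $x$. Their projections to $T_xP$ therefore make an angle of at most $2\pi/3$. So at least one sixth of all directions have the stated property, and $\vol(C\cap B(x,R/2))\ge V_n/6$.

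Integrate in both orders over the pairs $(x,y)\in\partial C\times C$ with $d(x,y)<R/2$, modulo $\Lambda_C$. This gives
\[
\tfrac16V_n\area(\Lambda_C\backslash\partial C)\le2V_{n-1}\vol(\Lambda_C\backslash C).
\]
Since $V_{n-1}/V_n=O(e^{-R/2})$, the lemma follows.
\end{proof}

\begin{prop}\label{equi}
There are numbers $R_T$ such that $S_T=S_{T,R_T}$ is equidistributing as $T\to\infty$.
\end{prop}

\begin{proof}
By the $C^1$ estimate in Proposition \ref{smooth}, we may replace $S_{T,R}$ by the pleated hypersurface $H\backslash U$.

Fix $T$. The orbit $\Gamma_0P$ projects to a finite set $\mathcal F_T$ of closed totally geodesic hypersurfaces of $M$, independent of $R$. Each piece of $H\backslash U$ is a finite cover of $\Lambda_C\backslash C$ and immerses isometrically in some $F\in\mathcal F_T$. Let $m_F\colon F\to\mathbb Z$ be the total multiplicity with which these pieces cover $F$.

The total variation of $m_F$ is at most the area of the boundaries of these pieces. By Lemma \ref{folner} and the $L^1$ Poincar\'e inequality on $F$, the function $m_F$ differs from its mean by $O_T(e^{-R/2})\|m_F\|_{L^1}$ in $L^1$. So for a large enough $R=R_T$, the probability measure induced by $H\backslash U$ is within $1/T$, in total variation, of a convex combination of those induced by the members of $\mathcal F_T$.

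As $T\to\infty$, the hyperplanes $P$ are distinct and converge to $e_0^\perp$. Their $\Gamma_0$-orbits are locally finite, so each orbit contains only finitely many of them. Hence a given hypersurface of $M$ belongs to $\mathcal F_T$ for only finitely many $T$. Theorem \ref{ms} completes the proof.
\end{proof}

\begin{prop}\label{filling}
For large $T$, the hypersurface $S_T$ is strongly filling.
\end{prop}

\begin{proof}
Let $p\ne p'$ be points of $\partial\Hy^{n+1}$. Take a point $x$ on the geodesic joining them, and let $\Pi$ be the hyperplane orthogonal to that geodesic at $x$. By Proposition \ref{equi} and the compactness of $\mathcal G_nM$, some lift of $S_T$ has a tangent plane at distance $o(1)$ from $T_x\Pi$, uniformly in $p,p'$.

By Lemma \ref{nearly} and the remark following it, the limit set of this lift is the image of a map that is uniformly $o(1)$-close to the inclusion of $\partial\Pi$, in the visual metric at $x$. For large $T$ the two maps are homotopic in $\partial\Hy^{n+1}-\{p,p'\}$. So the limit set separates $p$ from $p'$.
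\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The $S_T$ are $\pi_1$-injective, minimal and stable. Propositions \ref{smooth}, \ref{equi} and \ref{filling} give (1). The manifold $S_T$ is homeomorphic to $H\backslash U_C$, whose cone angles lie in $\{4\theta_T,\,4(\pi-\theta_T)\}$. This gives (2).

By Lemma \ref{nearly}, $\Delta_C$ is word-hyperbolic with boundary an $(n-1)$-sphere. Suppose that its finite-index subgroup $H$ were quasi-isometric to a symmetric space. After discarding a compact factor, that space would be negatively curved of dimension $n$. By Theorem \ref{qi}, $\Delta_C$ would act geometrically on it, contradicting \eqref{choice}. This proves (3).
\end{proof}

\subsection{Proof of Corollary \ref{groups}}
Pass to a torsion-free subgroup of finite index in $\Gamma$, and let $H=\pi_1(S_T)$ with $T$ large. Let $\eta=O(1/T)$ bound the principal curvatures of $S_T$. By Lemma \ref{nearly} and \eqref{bilip}, $H$ is convex cocompact and its limit set is an $(n-1)$-sphere. Volume comparison in $\ts$, together with \eqref{bilip}, gives
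\[
\delta(H)\le(n-1)\sqrt{\frac{1+\eta^2}{1-\eta^2}}<n-1+\epsilon .
\]

Assertion (2) is Theorem \ref{main}(3). It implies that the limit set is not a round sphere, so $\delta(H)>n-1$ by \cite{BK,Ka2}. It also follows that $H$ preserves no proper totally geodesic subspace. Being nonelementary, $H$ is therefore Zariski dense.

Finally, $S_T$ is embedded and two-sided in $H\backslash\Hy^{n+1}$. Convex cocompact subgroups of cocompact lattices of type I are separable \cite{BHW}. By Scott's criterion \cite{Sc}, $S_T$ embeds in a finite cover of $M$. The fundamental group of that cover splits over $H$. \qed

\subsection{Some questions}
\begin{q}
Does a closed arithmetic manifold of type I contain, as $\pi_1$-injective hypersurfaces, Gromov--Thurston cyclic branched covers of arbitrarily large degree? Our cone angles are close to $2\pi$.
\end{q}

\begin{q}
Do the groups $\pi_1(S_T)$ fall into infinitely many quasi-isometry classes?
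\end{q}

\begin{q}
Do arithmetic manifolds of dimension at least $5$ that are not of type I contain nearly geodesic hypersurfaces? Our construction needs both a totally geodesic hypersurface and reflections, and these manifolds provide neither. Theorem \ref{main} shows that such hypersurfaces need not be sought only among hyperbolic manifolds.
\end{q}

\end{document}
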